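\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage[parfill]{parskip}
\usepackage{amssymb, amsthm, amsfonts}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\eps}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\title[Duchon-Robert solutions for arbitrary interfaces]{Duchon-Robert solutions and shortest paths for arbitrary interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that every smooth periodic curve, of any size and not necessarily a graph, is the initial position of a global vortex sheet solution of the Euler equations which converges to the flat sheet. The solution is weak, but it conserves energy, the two fluids do not mix, and the vorticity is a singular measure. The method, based on curve shortening flow, also joins any two interfaces by a solution of least action.
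\end{abstract}
\maketitle

\section{Introduction}

Two perfect incompressible fluids of equal density fill the cylinder $M=\T\times\R$, where $\T=\R/2\pi\mathbb{Z}$. We write $z=(x,y)$ for a point of $M$. At the initial time the fluids occupy the regions $\Om_+$ above and $\Om_-$ below a closed curve $\Sigma_0$ which goes once around the cylinder. The velocity $u$ and the phase function $\chi$, equal to $\pm1$ in the two fluids, satisfy
\begin{equation}\label{euler}
\partial_tu+\dv(u\otimes u)+\nabla p=0,\qquad \dv u=0,\qquad \partial_t\chi+\dv(\chi u)=0 .
\end{equation}
In a classical \emph{vortex sheet}, the vorticity $\om=\operatorname{curl}u$ is carried by the curve separating the fluids. The basic example is the flat sheet
\[\Sigma_*=\{y=0\},\qquad \chi_*=\sgn y,\qquad u_*=-U\chi_*e_1,\]
where $U\ge0$ is a constant.

The Kelvin-Helmholtz instability makes the Cauchy problem ill-posed. Duchon and Robert \cite{DR} prescribed only the initial curve, and determined the initial vorticity by requiring the solution to converge to the flat sheet as $t\to\infty$. They obtained a global solution, analytic for $t>0$, when $\Sigma_0$ is a graph whose slope is small in the Wiener algebra. Beck, Sosoe and Wong \cite{BSW} extended the construction to fluids of different densities under gravity. Both arguments are perturbative. Here we solve the problem of Duchon and Robert for \emph{every} smooth curve $\Sigma_0$, in a class of weak solutions which have unmixed phases and are irrotational almost everywhere.

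The solution is found by minimizing an action. The natural obstacle is that minimizing sequences may develop fine layers in which the fluids slide past each other. We minimize only among isotopies of embedded curves, and we show that curve shortening flow, applied at each time, decreases the action up to boundary terms. The rate of decrease is the integral of $|\nabla u|^2$ off the curve. This gives an a priori estimate which needs no smallness, no graph structure and no sign for the vorticity.

We recall some related work. Analytic sheets exist for a short time \cite{SSBF}. Conversely, sheets of nonvanishing strength with a little regularity are analytic \cite{KL,W}; see the survey \cite{BL}. For the Cauchy problem, Delort \cite{De} constructed global weak solutions when the vorticity has one sign. Data of arbitrary sign are treated by convex integration in \cite{MS} and, very recently, in \cite{DW}; see also \cite{Li}. The solutions of \cite{MS,DW} cease to be sheets at once, and none of these results describes the large time behaviour. We know of no earlier solution of the Duchon-Robert problem for large curves.

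In the last section we treat the problem with two prescribed endpoints. Otto and Loeschcke observed that vortex sheets are the geodesics of a metric on the space of curves \cite{Lo}; see Izosimov and Khesin \cite{IK}. Minimizers have been studied in relaxed models which allow the phases to mix \cite{Br,Lo}. For a single fluid in vacuum, Liu, Pego and Slep\v{c}ev \cite{LPS} showed that the least action is typically not attained. We prove that for two fluids of equal density the least action between any two curves is attained by an unmixed solution of \eqref{euler}. The idea that topology constrains minimizers in two dimensions goes back to Shnirelman \cite{Sh}.

\section{The action of a vortex sheet}\label{sec:action}

An \emph{interface} is a smooth, embedded, non-contractible closed curve $\Sigma\subset M$ such that $\int_\Sigma y\ud x=0$. This last condition can always be arranged by a vertical translation. It says that $\int(\chi-\chi_*)=0$, where $\chi=\chi_\Sigma=\pm1$ on $\Om_\pm$, and it forces $\Sigma$ to meet $\Sigma_*$. We orient $\Sigma$ so that $\Om_+$ is on its left, and take the normal pointing into $\Om_+$. The arclength, unit tangent and curvature are $s$, $\tau=(\cos\theta,\sin\theta)$ and $\kappa=\theta_s$. We write $L$ for the length and $Y=\max_\Sigma|y|$ for the height. Unmarked norms are those of $L^2(M)$, and $\nabla^\perp=(-\partial_y,\partial_x)$.

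A \emph{path} $P$ is a continuous, piecewise smooth family of interfaces $\Sigma(t)$. Its normal velocity has mean zero, so it equals $f_s$ for a function $f$ on $\Sigma(t)$. The \emph{stream function} $\Psi$ of the path is the continuous function which equals $f$ on $\Sigma(t)$, is harmonic elsewhere, and is such that
\[\tilde\Psi:=\Psi-U|y|\]
is bounded. We use the tilde in the same way for other functions. The velocity $u=\nabla^\perp\Psi$ transports $\chi$ and is irrotational off the curve. We define
\[E=\int_M|u+U\chi e_1|^2=\int_M|\nabla\Psi-U\chi e_2|^2,\qquad \A(P)=\int E\ud t .\]

Fix $T\in(0,\infty]$ and two interfaces $\Sigma_0,\Sigma_1$. Let $\m$ be the infimum of $\A$ over paths on $[0,T]$ from $\Sigma_0$ to $\Sigma_1$. When $T=\infty$ we always assume that $U>0$ and $\Sigma_1=\Sigma_*$, and a path ending at $\Sigma_*$ is required to equal $\Sigma_*$ for large $t$.

Fix $\zeta\in C_c^\infty(-2,2)$ with $\zeta=1$ on $[-1,1]$, and put $\zeta_R=\zeta(y/R)$. For a ball $B$, let $\|\om\|_{H^{-2}(B)}$ be the supremum of $\langle\om,\phi\rangle$ over $\phi\in C_c^\infty(B)$ with $\|\phi\|_{H^2}\le1$.

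\begin{defn}\label{def:sheet}
A \emph{generalized vortex sheet} is a pair $(u,\chi)$ with the following properties.
\begin{enumerate}
\item $u-u_*$ is weakly continuous in time with values in $L^2(M)$, $\chi-\chi_*$ is continuous in time with values in $L^1(M)$, and $\chi\in\{-1,1\}$ almost everywhere.
\item The equations \eqref{euler} hold in the sense of distributions.
\item At almost every $(t,z)$ the vorticity vanishes to infinite order:
\[\|\om(t)\|_{H^{-2}(B_\rho(z))}=O(\rho^N)\quad\text{as }\rho\to0,\text{ for every }N.\]
\item The energy
\[\HH=\lim_{R=2^j\to\infty}\int_M\zeta_R\,(|u|^2-U^2)\]
exists and has the same value for almost every $t$.
\end{enumerate}
It has \emph{position} $\Sigma$ at time $t$ if $\chi(t)=\chi_\Sigma$ and $\om(t)$ is supported in $\Sigma$.
\end{defn}

Our main result is the following.

\begin{thm}\label{mainthm}
Let $U>0$ and let $\Sigma_0$ be any interface. There is a generalized vortex sheet $(u,\chi)$ on $[0,\infty)$ with position $\Sigma_0$ at $t=0$, such that:
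\begin{enumerate}
\item[(a)] $\om(t)$ is a finite measure whose total variation is bounded uniformly in $t\ge0$, and for almost every $t$ it is singular with respect to Lebesgue measure;
\item[(b)] $\HH=0$, that is, the energy equals that of the flat sheet;
\item[(c)] $\|u(t)-u_*\|_{L^2}+\|\chi(t)-\chi_*\|_{L^1}\to0$ as $t\to\infty$.
\end{enumerate}
Moreover, there are paths $P_n$, whose initial curves converge smoothly to $\Sigma_0$ and whose actions converge to $\m$, such that for every $T'<\infty$
\begin{equation}\label{conv}
u_n-u\to0\ \text{ in }L^2((0,T')\times M),\qquad \chi_n-\chi\to0\ \text{ in }C([0,T'];L^1).
\end{equation}
\end{thm}

The regularity obtained is much weaker than in \cite{DR}. We do not prove that the interface remains a curve for $t>0$, that the solution is unique, or that it is the solution of \cite{DR} when the data are small. The initial velocity is only shown to be attained weakly. The method uses the equality of the densities.

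We end this section with a second expression for the action. For a locally Lipschitz $F$ with $\nabla\tilde F\in L^2$, put
\[J(F)=\|\nabla\tilde F\|^2-4U\int_\T F(x,0)\ud x .\]
We have $(\chi-\chi_*)^2=-2\chi_*(\chi-\chi_*)$, and Green's formula gives $\int(\chi-\chi_*)F_y=2\int_\T F(x,0)\ud x-2\int_\Sigma F\ud x$. Therefore
\begin{equation}\label{EJ}
\int_M|\nabla F-U\chi e_2|^2=J(F)+4U\int_\Sigma F\ud x .
\end{equation}
By Dirichlet's principle, $\Psi$ minimizes the left side, and hence also $J$, among functions equal to $f$ on $\Sigma$.

To keep track of the last term, we \emph{mark} an interface with a primitive $h$ of the form $y\ud x$ on it, and we set $\mu=\int_\Sigma h\ud x$. A family of marked interfaces has a \emph{generator}
\[f=\dot h-y\dot x .\]
It does not depend on the parametrization. Direct differentiation shows that $f_s$ is the normal velocity and that
\begin{equation}\label{mudot}
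\dot\mu=\int_\Sigma f\ud x .
\end{equation}
Conversely, any choice of primitive $f$ of the normal velocity determines the evolution of the marking. For a marked path we always take $f$ to be the generator, so that
\begin{equation}\label{AJ}
\A(P)=\int J(\Psi)\ud t+4U\big(\mu(\text{end})-\mu(\text{start})\big).
\end{equation}
We mark $\Sigma_0$ and $\Sigma_1$ so that $\mu=0$. Every path between them can be marked accordingly, with $f=0$ for large $t$ if $T=\infty$. Finally, if a family depends on two parameters $a,b$, with generators $f^{(a)},f^{(b)}$, then
\begin{equation}\label{comm}
\partial_bf^{(a)}-\partial_af^{(b)}=x_by_a-y_bx_a .
\end{equation}

Section \ref{sec:mono} proves the monotonicity formula, and Section \ref{sec:seq} uses it to select a minimizing sequence. Section \ref{sec:dist} shows that the interface stays away from most of the fluid. Section \ref{sec:change} estimates the cost of changing the stream function. We pass to the limit in Section \ref{sec:limit}, and finish the proof of Theorem \ref{mainthm} in Section \ref{sec:large}. Sections \ref{sec:mono} to \ref{sec:limit} are written for all $T$. Constants may depend on $U$, $T$, $\Sigma_0$ and $\Sigma_1$.

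\section{The monotonicity formula}\label{sec:mono}

Let $\Sigma^\eps$ be the result of running curve shortening flow, $z_\eps=z_{ss}$, on an interface $\Sigma$ for time $\eps$. By the theorems of Gage and Hamilton \cite{GH} and Grayson \cite{Gr}, the flow exists for all $\eps\ge0$, remains embedded, and its curvature tends to zero. It is then eventually a graph, and converges exponentially, with all derivatives, to a horizontal circle. Since $\int\kappa\ud s=0$, each $\Sigma^\eps$ is an interface and the limit is $\Sigma_*$. In particular, any two interfaces are joined by a path, and $\m<\infty$. The flow depends smoothly on parameters, and it does not increase $L$ or $Y$.

We let the marking evolve with generator $\theta$. To fix the branch of $\theta$, lift $\Sigma$ to the plane. Take the continuous angle of the chord from $z(s)$ to $z(s')$, for $s<s'\le s+L$, which vanishes at $s'=s+L$, and let $s'\to s$. This branch depends smoothly on the curve and vanishes on $\Sigma_*$. By \eqref{mudot} and the exponential convergence,
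\begin{equation}\label{mubound}
|\mu(\Sigma_i^\eps)|\le C\min(\eps,1),\qquad i=0,1 .
\end{equation}

Given a marked path $P$, we obtain a marked path $P^\eps$ by flowing each of its curves. Let $f^\eps$ and $\Psi^\eps$ be its generator and stream function. We parametrize so that $z_\eps$ is normal. Then $\theta_t=f^\eps_{ss}+\kappa\,z_t\cdot\tau$, and \eqref{comm} gives the heat equation
\begin{equation}\label{heat}
\partial_\eps f^\eps=f^\eps_{ss}.
\end{equation}
Define
\[D=D(t,\eps)=\int_{M\setminus\Sigma^\eps(t)}|\nabla^2\Psi^\eps|^2 .\]

\begin{prop}\label{prop:mono}
For every $t$,
\begin{equation}\label{mono}
\partial_\eps J(\Psi^\eps)=-D .
\end{equation}
Moreover, for every vector field $Z\in H^1(M)$,
\begin{equation}\label{close}
\Big|\int_M\nabla(\Psi^\eps-\Psi)\cdot Z\Big|^2\le\big(\|Z\|^2+\eps\|\dv Z\|^2\big)\int_0^\eps D\ud\eps' .
\end{equation}
\end{prop}

\begin{proof}
We drop the superscript $\eps$. Let $\Om$ be one of $\Om_\pm$, let $\nu$ be its outward normal, and put $k=\pm\kappa$. The boundary moves with velocity $-k\nu$. We use Reilly's formula \cite{Re} in polarized form:
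\begin{equation}\label{reilly}
\int_\Om\big(\Delta\Phi\,\Delta G-\nabla^2\Phi:\nabla^2G\big)=\int_\Sigma\big(\Phi_\nu G_{ss}+G_\nu\Phi_{ss}+k\Phi_\nu G_\nu+k\Phi_sG_s\big)\ud s .
\end{equation}
Here $s$-derivatives act on traces. There is no contribution from infinity, because a bounded harmonic function on a half cylinder has exponentially decaying derivatives.

Let $\Phi=\Psi\mp Uy$. It is bounded and harmonic in $\Om$. Its trace solves \eqref{heat}, since $y$ does. Hence its derivative $\Phi'$ with respect to $\eps$, at fixed $z$, is bounded and harmonic with boundary values $\Phi_{ss}+k\Phi_\nu$. By \eqref{reilly},
\[\partial_\eps\int_\Om|\nabla\Phi|^2=\int_\Sigma\big(2\Phi_\nu\Phi_{ss}+k\Phi_\nu^2-k\Phi_s^2\big)=-\int_\Om|\nabla^2\Phi|^2-2\int_\Sigma k\Phi_s^2 .\]
Since $\Phi_s=f_s\mp U\sin\theta$, adding the two sides gives
\[\partial_\eps E=-D+8U\int_\Sigma\kappa f_s\sin\theta\ud s .\]
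On the other hand $x_\eps=x_{ss}=-\kappa\sin\theta$, so
\[\partial_\eps\int_\Sigma f\ud x=\int_\Sigma(f_{ss}x_s+fx_{sss})\ud s=2\int_\Sigma\kappa f_s\sin\theta\ud s .\]
Now \eqref{mono} follows from \eqref{EJ}.

For \eqref{close} we may assume $Z\in C_c^\infty$. Let $\varrho=-\dv Z$, and let $G$ be the bounded solution of $-\Delta G=\varrho$ in $\Om_\pm$ which vanishes on $\Sigma$. Then $\int\varrho G=\|\nabla G\|^2=\int Z\cdot\nabla G$, so $0\le\int\varrho G\le\|Z\|^2$. The derivative $G'$ is harmonic with boundary values $kG_\nu$. Green's formula and \eqref{reilly} give
\begin{align*}
\partial_\eps\int\varrho G&=-\sum_\pm\int_\Sigma kG_\nu^2=\int_{M\setminus\Sigma}|\nabla^2G|^2-\|\varrho\|^2,\\
\partial_\eps\int\varrho\Psi&=-\sum_\pm\int_\Sigma G_\nu(\Phi_{ss}+k\Phi_\nu)=\int_{M\setminus\Sigma}\nabla^2\Psi:\nabla^2G .
\end{align*}
The first line bounds $\int_0^\eps\int|\nabla^2G|^2$ by $\|Z\|^2+\eps\|\varrho\|^2$. Integrate the second line and apply the Cauchy-Schwarz inequality.
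\end{proof}

\section{The minimizing sequence}\label{sec:seq}

Let $\varphi_t$ be a family of diffeomorphisms, each obtained by flowing along compactly supported divergence-free fields. The path $\varphi P$ is transported by $(\partial_t\varphi+D\varphi\,u)\circ\varphi^{-1}$. By Dirichlet's principle,
\begin{equation}\label{deform}
\A(\varphi P)\le\iint|\partial_t\varphi+D\varphi\,u+U\chi e_1|^2 .
\end{equation}

\begin{lemma}\label{lem:ends}
Let $P'$ be a path whose endpoints are normal graphs over $\Sigma_0$ and $\Sigma_1$ of $C^1$ norm at most $\delta$, with $\delta$ small. It is defined on $[0,T]$, or on any interval $[0,t]$ with $t\ge1$ if $T=\infty$. Then there is a path $P$ from $\Sigma_0$ to $\Sigma_1$ with
\[\A(P)\le(1+C\delta)\A(P')+C\delta,\qquad\int Y_P\ud t\le\int Y_{P'}\ud t+C\delta .\]
\end{lemma}

\begin{proof}
Take area-preserving coordinates $(p,q)$ near $\Sigma_i=\{q=0\}$. The endpoint is $\{q=a(p)\}$, with $\int a\ud p=0$ and $\|a\|_{C^1}\le C\delta$. A primitive of $a$, cut off in $q$, is a Hamiltonian of $C^2$ norm $O(\delta)$ whose flow carries one curve to the other. Switch these two deformations on and off in time intervals of length $\min(T,1)/2$ at the two ends, and use \eqref{deform}. If $T=\infty$, continue the path by $\Sigma_*$.
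\end{proof}

\begin{prop}\label{prop:seq}
There are $\eps_n\to0$ and marked paths $P_n$ from $\Sigma_0^{\eps_n}$ to $\Sigma_1^{\eps_n}$ such that $\A(P_n)\to\m$ and
\begin{equation}\label{diss}
\int_0^\eps\!\!\int_0^TD_n\ud t\ud\eps'\le C\min(\eps,1)\qquad\text{for all }\eps>0 .
\end{equation}
Their energies $\HH_n(t)$ satisfy $\int\beta\HH_n\ud t\to0$ for every $\beta\in C_c^\infty(0,T)$, provided that $\int\beta=0$ in the case $T<\infty$.
\end{prop}

\begin{proof}
For $0<\sigma\le1$ put $\A_\sigma=\A+\sigma\int Y\ud t$. Its infimum $\m_\sigma$ decreases to $\m$ as $\sigma\to0$. Choose $P$ with $\A_\sigma(P)\le\m_\sigma+\sigma^2$, and let $I(\eps)=\int_0^\eps\int_0^TD$. By \eqref{AJ}, \eqref{mubound} and \eqref{mono},
\begin{equation}\label{Aeps}
0\le\A_\sigma(P^\eps)\le\A_\sigma(P)-I(\eps)+C\min(\eps,1).
\end{equation}
Thus $I$ is bounded. For small $\eps$, Lemma \ref{lem:ends} gives $\A_\sigma(P^\eps)\ge\m_\sigma-C\eps$. Hence $I(\eps)\le C_0\eps+\sigma^2$ for all $\eps$. Let $\eps_\sigma$ maximize $I(\eps)-2C_0\eps$. Then $C_0\eps_\sigma\le\sigma^2$, and $I(\eps_\sigma+\eps)-I(\eps_\sigma)\le2C_0\eps$ for all $\eps>0$.

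The path $Q=P^{\eps_\sigma}$ therefore satisfies \eqref{diss}. By \eqref{Aeps} and Lemma \ref{lem:ends}, it minimizes $\A_\sigma$ among paths with the same endpoints up to an error $C\sigma^2$. Also $\A(Q)\to\m$ and $\sigma\int Y_Q\ud t\to0$ as $\sigma\to0$. We take for $P_n$ these paths along a sequence $\sigma\to0$.

To treat the energy, write $\Psi=\Psi_1+U\Psi_0$. Here $\Psi_1$ is the bounded harmonic extension of $f$, while $\Psi_0$ vanishes on $\Sigma$ and $\Psi_0-|y|$ is bounded. Put
\[K_1=\|\nabla\Psi_1\|^2,\qquad K_0=\|\nabla\Psi_0-\chi e_2\|^2 .\]
Integration by parts shows that $\nabla\Psi_0$ is orthogonal to $\nabla\Psi_1$ and to $\nabla\Psi_0-\chi e_2$. It follows that $\HH=K_1-U^2K_0$. Comparison with $(|y|-Y)_+$ gives $K_0\le4\pi Y$. Hence $\int K_1\ud t\le2\A(Q)+2U^2\int K_0\ud t\le C/\sigma$.

Replace $t$ by $t+\alpha\int_0^t\beta$. This multiplies $\Psi_1$ by $(1+\alpha\beta)^{-1}$ and $\mathrm{d}t$ by $1+\alpha\beta$. Near-minimality gives
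\[\alpha\int\beta\HH\ud t\le C_\beta\Big(\sigma^2+\frac{\alpha^2}{\sigma}+|\alpha|\,\sigma\int Y\ud t\Big).\]
The choice $\alpha=\pm\sigma^{3/2}$ completes the proof.
\end{proof}

We record two consequences. First, $\A(P_n^\eps)\le C$ for all $n$ and $\eps$. Second, any path with the same endpoints as $P_n$ has action at least $\A(P_n)-o(1)$.

\section{The distance to the interface}\label{sec:dist}

Fix a finite $T'\le T$. In this section constants may depend on $T'$, but not on $n$, which we omit. Let $d=d(t,\eps,z)$ be the distance from $z$ to $\Sigma^\eps(t)$, and let $u$ be the velocity of $P^\eps$. We will estimate $\int\log_+(1/d)$, in the spirit of the logarithmic estimates of Crippa and De Lellis \cite{CD}.

Almost every $z$ has a unique nearest point $z^*$ on the curve. Let $k$ now denote the curvature at $z^*$, signed so that the area element at distance $r$ along the segment from $z^*$ to $z$ is $(1+kr)\ud r\ud s$. Then $1+kd\ge0$, and
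\begin{equation}\label{deq}
(\partial_t+u\cdot\nabla)d=\big(u(z)-u(z^*)\big)\cdot\nabla d,\qquad\partial_\eps(d^2+2\eps)=2(1+kd)\ge0 ,
\end{equation}
where $u(z^*)$ is the trace from the side of $z$. Put
\[K=K(t,\eps)=\int_{\{d<11\}}k_+d\ud z .\]

\begin{lemma}\label{lem:hardy}
Let $Z\subset\{d<11\}$ be a measurable set which contains the segment $(z^*,z]$ whenever it contains $z$. If $S\ge\max(|Z|,1)$, then
\[\int_Z\frac{|u(z)-u(z^*)|}{d}\ud z\le C\big(S\,D\log(2+K)\big)^{1/2}.\]
\end{lemma}

\begin{proof}
Consider one normal segment $0<r<r_0$ of $Z$, and let $j(r)=1+kr$. By Fubini's theorem, its contribution is at most $\int_0^{r_0}|\nabla u|\,w\,j\ud r$, where
\[w(r)=\frac1{j(r)}\int_r^{r_0}\frac{j(r')}{r'}\ud r'\le\log\frac{r_0}r+\frac{k_+r_0}{1+k_+r}.\]
For $k\ge0$ we have more precisely $w\le(\log(r_0/r)+kr_0)/j$. For either sign of $k$, integration gives
\[\int_0^{r_0}w^2j\ud r\le4\big(1+\log(1+k_+r_0)\big)\int_0^{r_0}j\ud r\le8\int_0^{r_0}\big(1+\log(1+2k_+r)\big)j\ud r .\]
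In the last step we used that, if $k\ge0$, the outer half of the segment carries at least half of its area. By Jensen's inequality, $\int_Zw^2\le CS\log(2+K)$. The Cauchy-Schwarz inequality finishes the proof.
\end{proof}

\begin{prop}\label{prop:dist}
Let $0<\eps\le\frac12$, $\ell=\log(1/\eps)$, $0<\gamma<\frac12$ and $t\le T'$. Then
\begin{equation}\label{height}
Y(\Sigma_n^\eps(t))\le C\ell^{1/2},
\end{equation}
\begin{equation}\label{porous}
|\{z:d(t,\eps,z)\le\eps^\gamma\}|\le C_\gamma\,\ell^{-1/4}.
\end{equation}
Moreover, let $B$ be a compact set disjoint from $\Sigma_0$. If $t_0$ is small and $n$ is large, there is $\eps'\le t_0^2$ such that $\Sigma_n^{\eps'}(t)$ misses $B$ for all $t\le t_0$.
\end{prop}

\begin{proof}
Let $\bar Y(\eps)=1+\sup_{t\le T'}Y(\Sigma^\eps(t))$. By \eqref{deq},
\[2K\le-\partial_\eps\int_M(144-d^2-2\eps)_+\ud z .\]
Hence $\int_{\eps/2}^\eps K\ud\eps'\le C\bar Y(\eps/2)$ for every $t\le T'$. We combine this with \eqref{diss}, using the inequalities of Cauchy-Schwarz and Jensen. For any $t_0\le T'$ we find $\eps'\in(\eps/2,\eps)$ at which
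\begin{equation}\label{good}
\int_0^{t_0}\big(D\log(2+K)\big)^{1/2}\ud t\le C\Big(t_0\log\big(2+\bar Y(\eps/2)/\eps\big)\Big)^{1/2}.
\end{equation}
If $\Phi$ is Lipschitz with bounded support, then \eqref{deq} and $\dv u=0$ give
\begin{equation}\label{Phi}
\Big|\partial_t\int_M\Phi(d)\Big|\le\int_M|\Phi'(d)|\,|u(z)-u(z^*)| .
\end{equation}

First let $\Phi=1$ on $[0,10]$, $\Phi=0$ on $[11,\infty)$, and let $\Phi$ be linear in between. A horizontal circle which meets the curve lies within distance $\pi$ of it. Therefore $\int\Phi(d)\ge2\pi Y$. For the same reason, the points with $10<d<11$ lie above or below the whole curve, and their segments fill a set of bounded area. Apply Lemma \ref{lem:hardy} with $S=C$, and \eqref{good} with $t_0=T'$. Since $Y$ decreases with $\eps$,
\[\bar Y(\eps)\le C\Big(\log\big(2+\bar Y(\eps/2)/\eps\big)\Big)^{1/2}.\]
For each $n$, the number $N=\sup_{\eps\le1/2}\bar Y(\eps)\ell^{-1/2}$ is finite. The last inequality gives $N\le C(\log(2+N))^{1/2}$, so $N\le C$. This proves \eqref{height}. The right side of \eqref{good} is now at most $C(t_0\ell)^{1/2}$.

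Next let $\Phi$ be a truncation of $\log_+(1/d)$, and take $Z=\{d<1\}$ and $S=C\ell^{1/2}$. The initial curves are uniformly smooth. So \eqref{Phi} gives, after removing the truncation,
\[\sup_{t\le T'}\int_M\log_+\frac1{d(t,\eps',z)}\ud z\le C\ell^{3/4}.\]
If $d(t,\eps,z)\le\eps^\gamma$, then $d(t,\eps',z)\le2\eps^\gamma$ by \eqref{deq}. Chebyshev's inequality yields \eqref{porous} for small $\eps$. For the remaining $\eps$ it follows from \eqref{height}.

Finally take $\eps=t_0^2$ and $\eps'$ as in \eqref{good}. We have $|\partial_td|\le|u(z)|+|u(z)-u(z^*)|$ and $\int_{\{d<1\}}|u|\le US+(SE)^{1/2}$. Hence, for $t\le t_0$,
\[\big\|\min(d(t,\eps'),1)-\min(d(0,\eps'),1)\big\|_{L^1}\le Ct_0^{1/2}\log(1/t_0).\]
Both functions are $1$-Lipschitz, so they are uniformly close when $t_0$ is small. This gives the last assertion.
\end{proof}

\section{Changing the stream function}\label{sec:change}

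If we transport $\Sigma_0$ with a modified stream function, we no longer arrive at $\Sigma_1$. We show that the error can be repaired at a cost which depends only on the \emph{uniform} size of the modification. This is the size used in Hofer's metric \cite{Ho}.

Call $F(t,z)$ \emph{admissible} if, locally uniformly in $t$, the function $\tilde F$ is bounded and Lipschitz in $z$ and $\|\nabla\tilde F\|$ is bounded. We also require that $e^{a\Delta}F$ be piecewise smooth for $a>0$ and, if $T=\infty$, that $F=U|y|$ for large $t$. Stream functions of our paths are admissible.

\begin{prop}\label{prop:change}
There is a nondecreasing function $\varpi$, with $\varpi(0+)=0$, which has the following property. Let $P$ be a marked path from $\Sigma_0^\eps$ to $\Sigma_1^\eps$ with generator $f$, and let $F$ be admissible with
\[\int_0^T\sup_{\Sigma(t)}|F-f|\ud t<\eta .\]
If $\eps+\eta$ is small enough, then
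\[\m\le\int_0^TJ(F)\ud t+\varpi(\eps+\eta).\]
When $T=\infty$ one can take $\varpi(r)=Cr$.
\end{prop}

The proof rests on a length estimate which takes effect after a delay. Delays of this kind were discovered by Sobnack and Topping \cite{ST}, with the area between two curves in place of $\eta$.

\begin{lemma}\label{lem:length}
Let $\Gamma_\lambda$, $0\le\lambda\le1$, be a marked path whose generator satisfies $|g|\le\eta$. If $\eps_2-\eps_1>\eta$, then
\[L(\Gamma_\lambda^{\eps_2})\le\frac{\eps_2-\eps_1}{\eps_2-\eps_1-\eta}\,L(\Gamma_0^{\eps_1}).\]
Moreover $|\mu(\Gamma_1^\eps)-\mu(\Gamma_0^\eps)|\le\eta\sup_\lambda L(\Gamma_\lambda^\eps)$ for every $\eps$.
\end{lemma}

\begin{proof}
By \eqref{heat} and the maximum principle, $|g^\eps|\le\eta$. The bound on $\mu$ then follows from \eqref{mudot}. Let $G=\int(g^\eps)^2\ud s\le\eta^2L$. We have
\begin{equation}\label{LG}
L_\eps=-\int\kappa^2\ud s,\qquad G_\eps\le-2\int(g^\eps_s)^2\ud s .
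\end{equation}
Therefore
\[L_\lambda=-\int\kappa g_s^\eps\ud s\le\frac\eta2\int\kappa^2\ud s+\frac1{2\eta}\int(g_s^\eps)^2\ud s\le-\partial_\eps\Big(\frac{\eta L}2+\frac G{4\eta}\Big).\]
The quantity in the last parentheses lies between $0$ and $\eta L$. It follows that $\int_{\eps_1+\eta\lambda}^{\eps_2}L\ud\eps$ is nonincreasing in $\lambda$. Since $L$ is nonincreasing in $\eps$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:change} for $T=\infty$]
The first part of the argument applies to all $T$. We may assume $\int J(F)\ud t\le\m$. Replace $F$ by $e^{a\Delta}F$, with $a>0$ sufficiently small on each unit time interval. This preserves the hypothesis on $\eta$ and changes $J(F)$ by an arbitrarily small amount in $L^1(\mathrm{d}t)$. So we may assume that $F$ is piecewise smooth with bounded spatial derivatives, locally in $t$, and that $J(F)$ is integrable.

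Extend $f-F$ from $\Sigma(t)$ to a smooth compactly supported function $g$, without increasing its supremum. Let $\Gamma_\lambda(t)$ be the image of $\Sigma_0^\eps$ under the flow of $\nabla^\perp H_\lambda$, where $H_\lambda=F+(1-\lambda)g$. We mark it so that its generator in $t$ is $H_\lambda$. Then $\Gamma_0=P$. By \eqref{comm}, the generator in $\lambda$ has derivative $\partial_\lambda H_\lambda=-g$ along flow lines. It vanishes at $t=0$, so it is bounded by $\eta$ for all $t$.

The stream function of the path $\Gamma_1$ has the same trace as $F$, so its value of $J$ is at most $J(F)$. By \eqref{AJ}, \eqref{mubound} and \eqref{mono}, for all $\delta\ge0$ and all finite $t\le T$,
\begin{equation}\label{comp}
\A\big(\Gamma_1^\delta|_{[0,t]}\big)\le\int_0^tJ(F)\ud t'+4U\mu(\Gamma_1^\delta(t))+C(\eps+\delta).
\end{equation}

Now let $T=\infty$. For large $t$, $\Gamma_0(t)$ is $\Sigma_*$ with $\mu=0$. For such $t$ and $2\eta\le\delta\le4\eta$, Lemma \ref{lem:length} gives
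\[L(\Gamma_\lambda^\delta(t))\le4\pi,\qquad|\mu(\Gamma_1^\delta(t))|\le4\pi\eta .\]
So \eqref{comp} is bounded uniformly in $t$ and $\delta$. Let $E(t,\delta)$ be the integrand of the action of $\Gamma_1^\delta$. There are then $t_j\to\infty$ with $\int_{2\eta}^{4\eta}E(t_j,\delta)\ud\delta\to0$.

By \eqref{LG}, each flow $\delta\mapsto\Gamma_1^\delta(t_j)$ satisfies $\int\kappa^2\le4\pi/\eta$ at some $\delta_j\in[2\eta,3\eta]$. The standard inequality $\partial_\delta\int\kappa^2\le C(1+\int\kappa^2)^3$ keeps this quantity bounded for a time independent of $j$. By parabolic regularity, a subsequence converges smoothly to an immersed curve shortening flow on an open interval of values of $\delta$. The limit curves are real analytic. After passing to a further subsequence, we fix $\delta$ in this interval such that $E(t_j,\delta)\to0$ and the phase functions converge.

The identity
\[U\partial_x\chi=\partial_y\Psi_x-\partial_x(\Psi_y-U\chi)\]
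shows that the limiting phase function is independent of $x$. It is not constant, and it is locally constant off the limit curve. So that curve contains a horizontal circle. Being analytic and of degree one around the cylinder, the curve is this circle traversed once, and the circle must be $\Sigma_*$. Thus $\Gamma_1^\delta(t_j)\to\Sigma_*$ smoothly. Apply Lemma \ref{lem:ends} to $\Gamma_1^\delta|_{[0,t_j]}$, use \eqref{comp}, and let $j\to\infty$.
\end{proof}

The case $T<\infty$ is completed in Section \ref{sec:two}. To apply the proposition we must approximate the generator uniformly by a smooth function on $M$. For a Lipschitz function $\Phi$ on $M$, let $S_\eps\Phi$ be the solution of \eqref{heat} on $\Sigma^\eps$ with initial value $\Phi|_\Sigma$. In particular $f^\eps=S_\eps\Psi$.

\begin{lemma}\label{lem:kernel}
With constants independent of the interface $\Sigma$,
\begin{equation}\label{square}
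\int_0^1\sup_{\Sigma^\eps}|f^\eps-e^{\eps\Delta}\Psi|^2\,\frac{\mathrm{d}\eps}\eps\le C\big(1+\|\nabla\tilde\Psi\|^2\big),
\end{equation}
\begin{equation}\label{S1}
\sup_{\Sigma^1}|S_1\Phi|\le C\|\Phi\|^{1/2}\|\Phi\|_{H^1}^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\eps\le1$ and $p\in\Sigma^\eps$. Then $S_\eps\Phi(p)=\int\Phi\ud m$ for a probability measure $m$. Along the flow,
\[(\partial_\eps-\partial_s^2)W=W_\eps-\nabla^2W(\tau,\tau)\]
for any smooth function $W(z,\eps)$. So $W$ is a supersolution whenever $W_\eps$ dominates the eigenvalues of $\nabla^2W$. We use two such functions. The first is $2-2\cos(x-x_p)+(y-y_p)^2+2\eps$. The second is the periodization in $x$ of Huisken's kernel \cite{Hu},
\[\rho(\rho^2+4\eps)^{-1/2}\exp\big(-|z-z_0|^2/(\rho^2+4\eps)\big).\]
They give
\[\int\dist(z,p)^2\ud m\le C\eps,\qquad m(B_\rho(z_0))\le C\rho/\sqrt\eps\quad(\rho\le1).\]

Let $\Phi=\sum_{j\ge0}\Phi_j$ be a Littlewood-Paley decomposition. The first bound and Bernstein's inequality give
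\[|S_\eps\Phi_j-e^{\eps\Delta}\Phi_j|\le C\sqrt\eps\,\|\nabla\Phi_j\|_\infty\le C2^j\sqrt\eps\,\|\nabla\Phi_j\| .\]
Divide $M$ into squares of side comparable to $2^{-j}$. The sum over the squares of $\sup|\Phi_j|^2$ is at most $C2^{2j}\|\Phi_j\|^2$. So the second bound gives
\[|S_\eps\Phi_j|^2\le\int\Phi_j^2\ud m\le C2^j\eps^{-1/2}\|\Phi_j\|^2 .\]
Summing at $\eps=1$ proves \eqref{S1}. Since also $\|e^{\eps\Delta}\Phi_j\|_\infty\le C\eps^{-1/2}\|\Phi_j\|$, we obtain
\[|S_\eps\Phi-e^{\eps\Delta}\Phi|\le C\sum_j\min\big(2^j\sqrt\eps,(2^j\sqrt\eps)^{-1/2}\big)\|\nabla\Phi_j\| .\]
Take $\Phi=\tilde\Psi$, square, and integrate against $\mathrm{d}\eps/\eps$. The Lipschitz function $U|y|$ contributes at most $C\sqrt\eps$ to the difference. This proves \eqref{square}.
\end{proof}

\section{Passage to the limit}\label{sec:limit}

\begin{prop}\label{prop:limit}
A subsequence of $P_n$ converges in the sense of \eqref{conv}, for every finite $T'\le T$, to a generalized vortex sheet with position $\Sigma_0$ at $t=0$. If $T<\infty$, its position at $t=T$ is $\Sigma_1$. If $T=\infty$, then $\HH=0$.
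\end{prop}

\begin{proof}
We fix $T'$, taking $T'=T$ when $T$ is finite, and pass to subsequences without comment. Put $e_k=2^{-2^k}$ for $k\ge3$.

\emph{Step 1: the phases.} Let $A_k=\{z:d(t,e_k,z)\le e_k^{1/8}\}$. By \eqref{porous}, $|A_k|\le C2^{-k/4}$. If $z\notin A_{k+1}$, then \eqref{deq} gives $d^2\ge e_k^{1/2}-2e_k>0$ for $e_{k+1}\le\eps\le e_k$. So $z$ stays in the same phase over this range of $\eps$. Since $\chi_n^\eps\to\chi_n$ as $\eps\to0$, summation gives
\[\|\chi_n(t)-\chi_n^{e_k}(t)\|_{L^1}\le C2^{-k/4}.\]
A translation of length at most $e_k^{1/8}$ changes $\chi_n^{e_k}$ only on $A_k$. By \eqref{height}, $\chi_n^{e_k}-\chi_*$ has uniformly bounded support. Hence the functions $\chi_n(t)-\chi_*$ lie in a fixed compact subset of $L^1$. The transport equation and the bound on the action make them weakly equicontinuous in $t$. They therefore converge in $C([0,T'];L^1)$, and the limit $\chi$ takes the values $\pm1$.

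Since $\|\nabla\tilde\Psi_n\|\le E_n^{1/2}+U\|\chi_n-\chi_*\|$, the sequence $v_n=\nabla\tilde\Psi_n$ is bounded in $L^2((0,T')\times M)$.

\emph{Step 2: compactness in space.} Let $\delta>0$ be small. By \eqref{square}, there is $\delta_1\in(0,\delta)$, independent of $n$, such that for each $n$ some $\eps\in[\delta_1,\delta]$ satisfies
\[\int_0^{T'}\sup_{\Sigma_n^\eps(t)}|f_n^\eps-e^{\eps\Delta}\Psi_n|\ud t<\delta .\]
Apply Proposition \ref{prop:change} to $P_n^\eps$, with $F=e^{\eps\Delta}\Psi_n$ for $t<T'$ and $F=\Psi_n^\eps$ for $t>T'$. We have $J(\Psi_n^\eps)\le J(\Psi_n)$ and $\int_0^TJ(\Psi_n)\ud t\to\m$. Therefore
\[\limsup_n\int_0^{T'}\big(J(\Psi_n)-J(e^{\eps\Delta}\Psi_n)\big)\ud t\le\varpi(3\delta).\]
The integrand differs from $\|v_n\|^2-\|e^{\eps\Delta}v_n\|^2$ by at most $C\eps^{1/4}(1+\|v_n\|)$. Indeed $\|e^{\eps\Delta}\chi_*-\chi_*\|\le C\eps^{1/4}$, and the $x$-average of $\tilde\Psi_n$ has $C^{1/2}$ seminorm at most $C\|v_n\|$. By Plancherel's theorem,
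\[\limsup_n\int_0^{T'}\|v_n-e^{\delta_1\Delta}v_n\|^2\ud t\le\varpi(3\delta)+C\delta^{1/4}.\]

Next, for $\eps\le\delta_1$, \eqref{close} and \eqref{diss} give
\[\int_0^{T'}\|e^{\delta_1\Delta}(v_n-\nabla\tilde\Psi_n^\eps)\|^2\ud t\le C\eps .\]
For fixed $\eps$, the sequence $\nabla\tilde\Psi_n^\eps$ is bounded in $L^2((0,T')\times M)$. By \eqref{height} it is the gradient of a bounded harmonic function outside a fixed strip, so its tails in $y$ are uniformly small. The operator $e^{\delta_1\Delta}\mathbf{1}_{\{|y|<R\}}$ is compact on $L^2(M)$. We conclude that finite rank orthogonal projections $\Pi$ on $L^2(M)$ can make
\begin{equation}\label{finrank}
\limsup_n\int_0^{T'}\|(1-\Pi)v_n\|^2\ud t
\end{equation}
arbitrarily small.

\emph{Step 3: compactness in time.} Let $X=\nabla^\perp\phi$, with $\phi\in C_c^\infty(M)$ and $\|X\|=1$. Suppose that $b_n(t)=\int(u_n+U\chi_ne_1)\cdot X$ converges weakly to $b$ in $L^2(0,T')$. Choose $a_n\in C_c^\infty(0,T')$ with $a_n'+b_n-b\to0$ in $L^2$. Then $a_n\to0$ uniformly. Let $\varphi_t$ be the flow of $X$ at time $a_n(t)$. By \eqref{deform},
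\[\A(\varphi P_n)\le\A(P_n)+\int\big(2a_n'b_n+(a_n')^2\big)\ud t+o(1)=\A(P_n)-\|b_n-b\|_{L^2(0,T')}^2+o(1).\]
So $b_n\to b$ strongly. By Step 1, $\int v_n\cdot\nabla\phi$ also converges strongly in $L^2(0,T')$. On the cylinder, gradients of test functions are dense among square integrable gradients. Together with \eqref{finrank}, this proves that $v_n$ converges strongly in $L^2((0,T')\times M)$. We have established \eqref{conv}.

\emph{Step 4: the equations.} Let $X(t,z)$ be smooth, divergence-free and compactly supported in $(0,T')\times M$. Let $\varphi_t$ be the flow of $X(t,\cdot)$ at time $\alpha$. Then \eqref{deform} gives
\[-o(1)\le2\alpha\iint(u_n+U\chi_ne_1)\cdot(\partial_tX+u_n\cdot\nabla X)+C_X\alpha^2 .\]
The term containing $\chi_n$ vanishes by the transport equation. Let $n\to\infty$, and then $\alpha\to0$ with either sign. This gives the Euler equations. The transport equation also passes to the limit.

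\emph{Step 5: the vorticity.} Taking $Z=\nabla\phi$ in \eqref{close}, we find for $\eps\le1$
\begin{equation}\label{omclose}
\int_0^{T'}\|\om_n-\om_n^\eps\|_{H^{-2}(M)}^2\ud t\le C\eps .
\end{equation}
So this norm is at most $\eps^{1/4}$ outside a set of times of measure $C\eps^{1/2}$. The measure $\om_n^\eps$ vanishes on $B_{\eps^\gamma}(z)$ whenever $d(t,\eps,z)>\eps^\gamma$. Let $Q\subset M$ be bounded. By \eqref{porous},
\[\big|\{(t,z)\in(0,T')\times Q:\ \|\om_n(t)\|_{H^{-2}(B_{\eps^\gamma}(z))}>\eps^{1/4}\}\big|\le C_{\gamma,Q}\big(\log(1/\eps)\big)^{-1/4}.\]
By Fatou's lemma the same holds for $\om$. These bounds are summable along $\eps=e_k$. By the Borel-Cantelli lemma, for almost every $(t,z)$ and all large $k$,
\[\|\om(t)\|_{H^{-2}(B_\rho(z))}\le e_k^{1/4}\le\rho^{1/(8\gamma)}\qquad\text{for }e_{k+1}^\gamma\le\rho\le e_k^\gamma .\]
Letting $\gamma\to0$ along a sequence gives property (3) of Definition \ref{def:sheet}.

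\emph{Step 6: the energy.} We have $|u_n|^2-U^2=|v_n|^2+2U\chi_*\,v_n\cdot e_2$. Let $Z_R=(\zeta_{2R}-\zeta_R)\chi_*e_2$. For large $R$ take $\eps=e^{-cR^2}$, with $c$ so small that \eqref{height} gives $Y<R$. The $x$-average of $\tilde\Psi_n^\eps$ is constant on each component of $\{|y|>Y\}$, so $\int\nabla\tilde\Psi_n^\eps\cdot Z_R=0$. By \eqref{close},
\[\int_0^{T'}\Big|\int_Mv_n\cdot Z_R\Big|^2\ud t\le CRe^{-cR^2}.\]
Hence the limit defining $\HH$ exists for almost every $t$, and $\HH_n\to\HH$ in $L^1(0,T')$. By Proposition \ref{prop:seq}, $\HH$ is constant, and it is zero if $T=\infty$.

We deduce a bound on $E=\|u+U\chi e_1\|^2$. Put $w=-(u_1+U\chi)$, so that
\[|u|^2-U^2=|u+U\chi e_1|^2+2U\chi w .\]
For $\psi\in C_c^\infty(\R)$, the equations \eqref{euler} give $\partial_t\int\psi(y)w=\int\psi'(y)\,wu_2$. For $0<b\le1$, let $\psi_b(y)$ be smooth, with $|\psi_b|\le1$ and $\psi_b=\chi_*$ for $|y|\ge b^2$. Put $I_b=\lim_R\int\zeta_R\psi_bw$. Then, for almost all times,
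\begin{equation}\label{Ib}
|I_b(t')-I_b(t)|\le C_b\int_t^{t'}E,\qquad|E+2UI_b-\HH|\le C\big(b+\|\chi-\chi_*\|\big)E^{1/2}.
\end{equation}
The constants here do not depend on $T'$. Thus $E$ is essentially bounded on $(0,T')$. By the Euler equations, $u-u_*$ has a representative which is weakly continuous on $[0,T']$ with values in $L^2$.

\emph{Step 7: the endpoints.} Step 1 gives $\chi(0)=\chi_{\Sigma_0}$. Let $\phi\in C_c^\infty(M\setminus\Sigma_0)$. By the last assertion of Proposition \ref{prop:dist} and \eqref{omclose},
\[\int_0^{t_0}\langle\om(t),\phi\rangle^2\ud t\le C_\phi\,t_0^2\]
for small $t_0$. By weak continuity, $\langle\om(0),\phi\rangle=0$. If $T<\infty$, the proof of Proposition \ref{prop:dist} can be started from $t=T$, and the same argument applies there.
\end{proof}

\section{Large times}\label{sec:large}

Let $T=\infty$, and let $(u,\chi)$ be given by Proposition \ref{prop:limit}. By Fatou's lemma, $\int_0^\infty E\ud t\le\m$. It remains to prove parts (a) and (c) of Theorem \ref{mainthm}.

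Let $\phi\in C_c^\infty((0,\infty)\times M)$. Since $\Delta|y|$ is twice the length measure on $\Sigma_*$,
\[J(\Psi_n+\alpha\phi)=J(\Psi_n)-2\alpha\langle\om_n,\phi\rangle+\alpha^2\|\nabla\phi\|^2 .\]
Apply Proposition \ref{prop:change} to $P_n$ and $F=\Psi_n+\alpha\phi$, with $\varpi(r)=Cr$. Letting $n\to\infty$ and then $\alpha\to0$, we get
\[\Big|\int\langle\om,\phi\rangle\ud t\Big|\le C\int\|\phi(t)\|_\infty\ud t .\]
So $\om(t)$ is a measure of total variation at most $C$ for almost every $t$, and by weak continuity for every $t$. Test property (3) of Definition \ref{def:sheet} with rescalings of a fixed bump function. By the Lebesgue differentiation theorem, the absolutely continuous part of $\om(t)$ vanishes for almost every $t$. This proves (a).

For (c), finiteness of the action is not enough, because any stack of horizontal layers of the two fluids has $E=0$. Such states are excluded by the monotonicity formula.

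\begin{lemma}\label{lem:flat}
At each time along a path, with $\mathcal{D}=\int_0^\infty D\ud\eps$,
\[\|\chi-\chi_*\|_{L^1}\le C\big(\mathcal{D}+E+E^{1/3}\big).\]
\end{lemma}

\begin{proof}
Let $\bar\Psi(y)$ be the $x$-average of $\Psi$. It attains its minimum at some $y_0$. Adding a constant to $f$ changes neither side of the inequality, so we may assume $\bar\Psi(y_0)=0$. Put $W=\|\nabla(\Psi-U|y-y_0|)\|$. Comparing \eqref{EJ} with the same identity centred at height $y_0$, we find $J(\Psi)=W^2$.

As $\eps\to\infty$, $\Sigma^\eps$ converges smoothly to $\Sigma_*$, and $f^\eps$ converges smoothly to a constant $f^\infty\ge\min f^1$. Hence $J(\Psi^\eps)\to-8\pi Uf^\infty$, and \eqref{mono} gives
\[W^2=\mathcal{D}-8\pi Uf^\infty .\]
Let $\Phi=\Psi-\bar\Psi$. By Poincar\'e's inequality in $x$, $\|\Phi\|\le E^{1/2}$ and $\|\Phi\|_{H^1}\le CW$. Since $\bar\Psi\ge0$, \eqref{S1} gives $f^1\ge S_1\Phi\ge-CE^{1/4}W^{1/2}$. Therefore $W^2\le2\mathcal{D}+CE^{1/3}$.

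Let $\chi_0=\sgn(y-y_0)$. Then $U\|\chi-\chi_0\|\le W+E^{1/2}$ and $\|\chi-\chi_0\|^2=2\|\chi-\chi_0\|_{L^1}$. Finally, since $\int(\chi-\chi_*)=0$,
\[\|\chi_*-\chi_0\|_{L^1}=\Big|\int(\chi-\chi_0)\Big|\le\|\chi-\chi_0\|_{L^1}.\]
These bounds together prove the lemma.
\end{proof}

By \eqref{diss}, $\int_0^\infty(\mathcal{D}_n+E_n)\ud t\le C$. So for each $\delta>0$, the set of times at which $\|\chi_n-\chi_*\|_{L^1}>\delta$ has measure at most $C_\delta$. By Fatou's lemma this holds for $\chi$ as well. The function
\[q(t)=\int|\chi-\chi_*|\,|\tanh y|=-\int(\chi-\chi_*)\tanh y\]
satisfies $|q'|\le CE^{1/2}$, by the transport equation. It is therefore uniformly continuous, and it must tend to zero. Since $\|\chi-\chi_*\|_{L^1}\le8\pi b+q/\tanh b$ for every $b>0$, we obtain $\|\chi(t)-\chi_*\|_{L^1}\to0$.

Now return to \eqref{Ib}. Each $I_b$ has a limit as $t\to\infty$. So $E$ is essentially bounded on $(0,\infty)$, and its essential oscillation at infinity is at most $Cb$ for every $b$. Hence $E$ has an essential limit, which is zero because $E$ is integrable. By weak continuity, $\|u(t)-u_*\|\to0$ as $t\to\infty$. This completes the proof of Theorem \ref{mainthm}.

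\section{Shortest paths between two interfaces}\label{sec:two}

Now let $T<\infty$ and $U\ge0$, and let $\Sigma_0,\Sigma_1$ be arbitrary. The only missing step is the end of the proof of Proposition \ref{prop:change}.

\begin{proof}[Proof of Proposition \ref{prop:change} for $T<\infty$]
Consider a sequence of paths and functions as in the statement, with $\eps,\eta\to0$. Construct $\Gamma_\lambda(t)$ as in Section \ref{sec:change}, and write $\Gamma_\lambda=\Gamma_\lambda(T)$. This is a marked path starting at $\Sigma_1^\eps$, and its generator $g$ is bounded by $\eta$.

Fix a small $\delta_0>0$. Once $2\eta\le\delta_0$, Lemma \ref{lem:length} gives, for $\delta\ge\delta_0$,
\[L(\Gamma_\lambda^\delta)\le C,\qquad|\mu(\Gamma_1^\delta)|\le C(\eps+\delta+\eta).\]
By \eqref{LG}, we can choose $\delta\in[\delta_0,2\delta_0]$ such that
\[\int_{\Gamma_1^\delta}\kappa^2\ud s\le\frac C{\delta_0},\qquad\int_0^1\!\!\int_{\Gamma_\lambda^\delta}(g_s^\delta)^2\ud s\ud\lambda\le\frac{C\eta^2}{\delta_0}.\]
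Along a subsequence, $\delta$ converges to some $\delta_*$.

The first inequality shows that the constant speed parametrizations of $\Gamma_1^\delta$ converge in $C^1$, along a further subsequence, to an immersed closed curve $\Gamma$. The second shows that the area swept out by $\Gamma_\lambda^\delta$ tends to zero. So the phase functions of $\Gamma_1^\delta$ converge in $L^1$ to that of $\Sigma_1^{\delta_*}$, and $\Gamma$ contains $\Sigma_1^{\delta_*}$. Lemma \ref{lem:length}, with $\eps_2=\delta$ and $\eps_1=\delta-\sqrt\eta$, gives $L(\Gamma)\le L(\Sigma_1^{\delta_*})$. Hence $\Gamma$ is $\Sigma_1^{\delta_*}$ traversed once.

Thus $\Gamma_1^\delta$ is eventually a normal graph over $\Sigma_1$ of $C^1$ norm $O(\delta_0)$. Lemma \ref{lem:ends} and \eqref{comp} give
\[\m\le\int_0^TJ(F)\ud t+C\delta_0\]
along the subsequence. Since the sequence and $\delta_0$ were arbitrary, a function $\varpi$ with the required property exists.
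\end{proof}

Proposition \ref{prop:limit} now applies with $T'=T$. The action passes to the limit by \eqref{conv}, and we obtain the following result.

\begin{thm}\label{thm:two}
Let $U\ge0$ and $0<T<\infty$, and let $\Sigma_0,\Sigma_1$ be any two interfaces. There is a generalized vortex sheet $(u,\chi)$ on $[0,T]$, with positions $\Sigma_0$ at $t=0$ and $\Sigma_1$ at $t=T$, such that
\[\int_0^T\!\!\int_M|u+U\chi e_1|^2=\m .\]
It is the limit, in the sense of \eqref{conv}, of paths whose endpoints converge smoothly to $\Sigma_0$ and $\Sigma_1$.
\end{thm}

When $U=0$, the number $(T\m)^{1/2}$ is the distance between $\Sigma_0$ and $\Sigma_1$ in the metric of Otto and Loeschcke. The solution then has constant speed $\|u(t)\|=(\m/T)^{1/2}$ for almost every $t$, and its length equals this distance. For finite $T$ we have no linear bound on $\varpi$, and we do not know whether the vorticity is a measure.

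\begin{thebibliography}{99}

\bibitem{BL} C. Bardos and D. Lannes, \emph{Mathematics for 2d interfaces}, Panor. Synth\`eses \textbf{38} (2012).

\bibitem{BSW} T. Beck, P. Sosoe and P. Wong, \emph{Duchon-Robert solutions for the Rayleigh-Taylor and Muskat problems}, arXiv:1209.1113.

\bibitem{Br} Y. Brenier, \emph{A homogenized model for vortex sheets}, Arch. Rational Mech. Anal. \textbf{138} (1997).

\bibitem{CD} G. Crippa and C. De Lellis, \emph{Estimates and regularity results for the DiPerna-Lions flow}, J. Reine Angew. Math. \textbf{616} (2008).

\bibitem{De} J.-M. Delort, \emph{Existence de nappes de tourbillon en dimension deux}, J. Amer. Math. Soc. \textbf{4} (1991).

\bibitem{DW} J. Demmel and E. Wiedemann, \emph{Existence of vortex sheets without distinguished sign}, arXiv:2612.48557.

\bibitem{DR} J. Duchon and R. Robert, \emph{Global vortex sheet solutions of Euler equations in the plane}, J. Differential Equations \textbf{73} (1988).

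\bibitem{GH} M. Gage and R. S. Hamilton, \emph{The heat equation shrinking convex plane curves}, J. Differential Geom. \textbf{23} (1986).

\bibitem{Gr} M. Grayson, \emph{Shortening embedded curves}, Ann. of Math. \textbf{129} (1989).

\bibitem{Ho} H. Hofer, \emph{On the topological properties of symplectic maps}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{115} (1990).

\bibitem{Hu} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. \textbf{31} (1990).

\bibitem{IK} A. Izosimov and B. Khesin, \emph{Vortex sheets and diffeomorphism groupoids}, arXiv:1705.01603.

\bibitem{KL} V. Kamotski and G. Lebeau, \emph{On 2D Rayleigh-Taylor instabilities}, Asymptot. Anal. \textbf{42} (2005).

\bibitem{Li} S. Li, \emph{Global weak solutions to the two-dimensional Euler equations with initial vorticity of arbitrary sign}, arXiv:2611.39779.

\bibitem{LPS} J.-G. Liu, R. L. Pego and D. Slep\v{c}ev, \emph{Least action principles for incompressible flows and geodesics between shapes}, arXiv:1604.03387.

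\bibitem{Lo} C. Loeschcke, \emph{On the relaxation of a variational principle for the motion of a vortex sheet in perfect fluid}, doctoral thesis, Universit\"at Bonn, 2013.

\bibitem{MS} F. Mengual and L. Sz\'ekelyhidi Jr., \emph{Dissipative Euler flows for vortex sheet initial data without distinguished sign}, arXiv:2005.08333.

\bibitem{Re} R. C. Reilly, \emph{Applications of the Hessian operator in a Riemannian manifold}, Indiana Univ. Math. J. \textbf{26} (1977).

\bibitem{Sh} A. I. Shnirelman, \emph{The geometry of the group of diffeomorphisms and the dynamics of an ideal incompressible fluid}, Mat. Sb. \textbf{128} (1985).

\bibitem{ST} A. Sobnack and P. M. Topping, \emph{Delayed parabolic regularity for curve shortening flow}, arXiv:2408.04049.

\bibitem{SSBF} C. Sulem, P.-L. Sulem, C. Bardos and U. Frisch, \emph{Finite time analyticity for the two and three dimensional Kelvin-Helmholtz instability}, Comm. Math. Phys. \textbf{80} (1981).

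\bibitem{W} S. Wu, \emph{Mathematical analysis of vortex sheets}, Comm. Pure Appl. Math. \textbf{59} (2006).

\end{thebibliography}
\end{document}
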